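\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\s{\mathbb{S}}
\def\r{\mathbb{R}}

\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Index one and genus three in a spherical space form]{An index one minimal surface of genus three in a spherical space form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an embedded minimal surface of genus three and index one in the quotient of the round
$3$-sphere by the binary octahedral group. Hence Schoen's conjecture on the genus of index one minimal
surfaces fails even in constant curvature. The index is computed from the metric induced by the Gauss
map into $\s^2\times\s^2$.
\end{abstract}

\maketitle

\section{Introduction}
A closed orientable $3$-manifold with positive Ricci curvature contains no closed two-sided stable minimal
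surface, so that the simplest two-sided ones have index one. Ros [R1] proved that these have genus at
most three. His bound also holds for nonnegative Ricci curvature, and then it is attained by the Schwarz
P surface in the cubic torus (Ross [Ro]). Schoen conjectured that the genus is at most two when the Ricci
curvature is positive (see [N] and [V, Conjecture 1.1]).

For general metrics the conjecture was disproved by Ros [R2]. Starting from the P surface, he built a
metric of positive sectional curvature on $\r\mathbb{P}^3$ which contains a minimal surface of genus
three and index one. For metrics of constant curvature the known results go in the opposite direction.
The conjecture holds in the round $\s^3$, $\r\mathbb{P}^3$, $L(3,1)$ and $L(3,2)$ (see [RR], [V]), and
Viana [V] proved it for embedded surfaces in all spherical space forms whose fundamental group has order
at least a certain $p_0$. As far as we know, it has remained open whether it holds in every spherical
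space form. In this article we show that it does not.

Our starting point is an idea of Castro and Urbano [CU, Theorem 3 and Proposition 6]. The Gauss map of a
minimal surface of $\s^3$ is a minimal Lagrangian immersion in $\s^2\times\s^2$, its metric is governed by
the sinh-Gordon equation, and in this metric the Jacobi operator of the surface becomes $\Delta+1$. The
Gauss map need not descend to a quotient of $\s^3$, but its metric does. Index one then means that the
first positive eigenvalue of this metric is at least $1$, which is their condition of Hamiltonian stability.

In section 2 we recall this correspondence and describe minimal quadrilaterals of $\s^3$ by solutions of
the sinh-Gordon equation on a rectangle. In section 3 we estimate these solutions (Propositions 2 and 3).
In section 4 we choose one whose quadrilateral generates, by reflections, an embedded surface of genus
$97$ in $\s^3$ (Theorem 1). Surfaces of this kind go back to Karcher, Pinkall and Sterling [KPS], and many
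more were found numerically by Bobenko, Heller and Schmitt [BHS]. Ours may well be among the latter; we
construct it because we need the estimates. In section 5 we split the second variation according to the
symmetries, a method used in [Ro], [KW] and [KS], and we obtain the main result (Theorem 2):
\begin{quote}
{\em The octahedral space $\s^3/O^*$, with its metric of constant curvature $1$, contains a closed
embedded orientable minimal surface of genus three, index one and nullity three.}
\end{quote}

No differential equation is solved numerically. The decimal constants are bounds for explicit elementary
expressions or for values of the gamma function.

\section{Minimal surfaces in $\s^3/O^*$}
We identify $\r^4$ with the quaternions $z=z_0+z_1i+z_2j+z_3k$. The binary octahedral group $O^*$ consists
of the $48$ unit quaternions whose coordinates are a permutation of $(\pm1,0,0,0)$,
$(\pm1,\pm1,\pm1,\pm1)/2$ or $(\pm1,\pm1,0,0)/\sqrt2$. It acts freely on $\s^3$ by left multiplication.
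Its elements
\begin{equation}\label{roots}
e_1=\frac{i-j}{\sqrt2},\quad e_2=\frac{j-k}{\sqrt2},\quad e_3=k,\quad e_4=\frac{1-i-j-k}{2}
\end{equation}
satisfy $\langle e_1,e_2\rangle=\langle e_3,e_4\rangle=-1/2$ and $\langle e_2,e_3\rangle=-1/\sqrt2$, the
other pairs being orthogonal. So the reflections $z\mapsto-e_m\bar ze_m$ generate the Coxeter group $F_4$,
of order $1152$, with fundamental tetrahedron
$\mathcal T=\{z\in\s^3:\langle z,e_m\rangle\ge0,\ 1\le m\le 4\}$. The involution
\[
\tau(z)=l\,z\,j^{-1},\qquad l=(j+k)/\sqrt2,
\]
exchanges $e_1$ with $e_4$ and $e_2$ with $e_3$. Together with $F_4$ it generates a group $G$ of order
$2304$. The $1152$ rotations in $G$ have the form $z\mapsto azb^{-1}$ with $a,b\in O^*$, and there are
exactly $1152$ such maps. Thus $G$ contains all of them, and in particular it contains the action of $O^*$.

\subsection{The Gauss map}
Let $X$ be a minimal immersion in $\s^3$ with metric $g$, unit normal $N$ and second fundamental form
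$\sigma$. Its Gauss map is $(N\bar X,\bar XN)$, with values in $\s^2\times\s^2$. By [CU] it induces the
metric $g_\Phi=(2+|\sigma|^2)g$, and the second variation of the area of $X$ is
\begin{equation}\label{Q}
Q(f)=\int\left(|\nabla f|^2_{g_\Phi}-f^2\right)dv_{g_\Phi}.
\end{equation}
If the surface and its normal are invariant under $O^*$, then $g_\Phi$ and $\bar XN$ descend to the
quotient. The three coordinates of $\bar XN$ are Jacobi fields.

\subsection{Minimal quadrilaterals}
Let $R=[0,1]\times[-L,L]$, with sides $S_1=\{y=L\}$, $S_2=\{x=0\}$, $S_3=\{x=1\}$, $S_4=\{y=-L\}$ and
corner $c=(0,L)$. We also denote by $\tau$ the map $(x,y)\mapsto(1-x,-y)$, and we write
\[
R^+=R\cap\{y\ge0\},\qquad d=L-y,\qquad [f]=\int_0^1f\,dx .
\]
By a {\em solution} we mean a pair $V_1,V_2$ of positive $\tau$-invariant functions on
$R\setminus\{c,\tau c\}$, with constant product, such that $w=\log V_1$ satisfies
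\begin{equation}\label{sinh}
w_{xx}+w_{yy}=V_2-V_1,\qquad \partial_\nu w=0\ \hbox{ on the sides},
\end{equation}
and $w-\frac23\log\hbox{dist}(\cdot,c)$ is bounded near $c$. We put $V=V_1+V_2$, $a=\sqrt{V_2/2}$ and
$b=\sqrt{V_1/2}$.

The forms $a^2(dx^2+dy^2)$ and $ab\,(dy^2-dx^2)$ satisfy the Gauss and Codazzi equations, so they define a
minimal immersion $X:R\to\s^3$. With $T=X_x/a$ and $Y=X_y/a$ we have
\begin{equation}\label{frame}
N_x=bT,\quad N_y=-bY,\quad T_x=-aX-bN+\tfrac12w_yY,\quad Y_x=-\tfrac12w_yT .
\end{equation}
Moreover $g_\Phi=V(dx^2+dy^2)$, so the integrand of (\ref{Q}) is $(f_x^2+f_y^2-Vf^2)\,dx\,dy$. In the
coordinate $(x+id)^{2/3}$ the conformal factor of $X$ is bounded above and below near $c$. After reflection
in the sides it is smooth, by elliptic regularity. Thus $X$ is a smooth quadrilateral, with angles $\pi/3$
at $c$ and $\tau c$ and right angles at the other corners.

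By (\ref{sinh}) the inner unit conormal $n_m$ is constant along $S_m$. Hence $X$ meets the great sphere
$n_m^\perp$ orthogonally along $S_m$ and extends across it by reflection. We have
$\langle n_1,n_2\rangle=\langle n_3,n_4\rangle=-1/2$ and $\langle n_1,n_3\rangle=\langle n_2,n_4\rangle=0$,
and we define $\alpha,\beta\in[0,\pi]$ by
\[
\cos\alpha=-\langle n_2,n_3\rangle,\qquad\cos\beta=-\langle n_1,n_4\rangle .
\]
The symmetry $\tau$ of $R$ is induced by a rotation of $\s^3$, which preserves $N$ and exchanges $n_1$ with
$n_4$ and $n_2$ with $n_3$.

Let $p(y)=-[w_y]$. For fixed $|y|<L$ set $\gamma(x)=\frac12\int_0^x(w_y+p)$,
$\hat T=\cos\gamma\,T-\sin\gamma\,Y$ and $\hat Y=\sin\gamma\,T+\cos\gamma\,Y$. Then (\ref{frame}) gives
\begin{equation}\label{gauge}
\hat T_x=-\cos\gamma\,(aX+bN)-\tfrac p2\hat Y,\qquad \hat Y_x=-\sin\gamma\,(aX+bN)+\tfrac p2\hat T .
\end{equation}
Since $\gamma(0)=\gamma(1)=0$, the curve $\hat T$ joins $n_2$ to $-n_3$, and its length is at most
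$([V]/2+p^2/4)^{1/2}$. This proves the first formula below. The second one is the integral of
$\Delta_gX=-2X$.

\begin{proposition}\label{P1}
For any solution, if $\ell_m$ is the length of $X(S_m)$, then
\begin{equation}\label{exact}
[V]\ge2\alpha^2-\frac{p^2}{2},\qquad 2\int_RX\,dv_g=\ell_1(n_1+n_4)+\ell_2(n_2+n_3).
\end{equation}
\end{proposition}

\section{Solutions of the sinh-Gordon equation}
For $f=\sum_{n\ge0}f_n\cos n\pi x$ we write $\|f\|=\sum|f_n|$. This norm is submultiplicative, and it is
always taken at fixed $y$. Throughout the section
\begin{equation}\label{box}
0.95\le L\le1.26,\qquad 0.01\le A\le0.075,\qquad 1.23\le H\le1.25 .
\end{equation}

\subsection{The singular part}
Let $g_n(y)=\sinh(n\pi y)/\cosh(n\pi L)$ for odd $n$ and $g_n(y)=\cosh(n\pi y)/\sinh(n\pi L)$ for even $n$.
The function
\[
w_0=-\frac23\sum_{n\ge1}\frac{g_n(y)}{n}\cos n\pi x
\]
is harmonic and $\tau$-invariant. It has the required singularity at $c$, and $\partial_yw_0=\pi/3$ on
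$S_1\setminus\{c\}$. On $R^+$ we compare it with
\[
\omega=\tfrac23\log|1-qe^{i\pi x}|=-\frac23\sum_{n\ge1}\frac{q^n}{n}\cos n\pi x,\qquad
q=\frac{\sinh\pi y}{\sinh\pi L}\le q_0:=e^{-\pi d}.
\]
Put $\epsilon=e^{-2\pi L}<0.00256$. We have $|g_1-q|\le2\epsilon$, $|g_n-q_0^n|\le1.01e^{-n\pi L}$ and
$q_0-q=\epsilon(q_0^{-1}-q_0)/(1-\epsilon)$. Using $q_0^n-q^n\le nq_0^{n-1}(q_0-q)$ for $n\ge2$, we get
\begin{equation}\label{rem}
\|w_0-\omega\|\le\tfrac23(2+0.53+2.01)\,\epsilon<0.008 .
\end{equation}

Write $(1-z)^{1/3}=1-\sum b_nz^n$. The $b_n=\frac13,\frac19,\frac5{81},\dots$ are positive and decreasing,
with sum $1$, while $(1-z)^{-1/3}$ has positive coefficients. We multiply these series by their conjugates
and use the classical formula
\begin{equation}\label{gamma}
\left[|1-e^{i\pi x}|^{-2s}\cos n\pi x\right]=\frac{\Gamma(1-2s)}{\Gamma(1-s)^2}\,
\frac{s(s+1)\cdots(s+n-1)}{(1-s)(2-s)\cdots(n-s)}
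\end{equation}
for $s=\pm1/3$. For $n\ge1$ this gives
\begin{equation}\label{coef}
\begin{array}{ll}
[e^\omega]\le1+0.133q^2,&\quad -b_nq^n\le[e^\omega\cos n\pi x]\le0,\\[2pt]
{}[e^{-\omega}]\le1+0.462q^2,&\quad 0\le[e^{-\omega}\cos n\pi x]\le0.731q^n,
\end{array}
\end{equation}
where $0.731$ can be replaced by $0.585$ if $n\ge2$. In particular
$\|e^\omega\|=2[e^\omega]-(1-q)^{2/3}\le1.43(1+q)^{2/3}$.

\subsection{A priori estimates}
A {\em datum} consists of parameters $L,A,H$ as in (\ref{box}), a continuous function $\varphi$ on $[0,L]$
with $\varphi(0)=0$ and $-2\le\varphi\le0.1$, and a continuous function $\eta$ on $R^+$ with $[\eta]=0$ and
$\|\eta\|\le0.062$. It defines on $R^+$ the functions
\[
V_1=v\,e^{w_0+\eta},\quad V_2=u\,e^{-w_0-\eta},\qquad v(y)=v(0)e^{\varphi(y)},\quad u(y)=u(0)e^{-\varphi(y)},
\]
normalized by $\int_{R^+}V_2=A$ and $v(0)+u(0)=H$. We extend $V_1,V_2$ to $R$ by $\tau$.

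By (\ref{rem}), $w_0+\eta=\omega+\xi$ with $[\xi]=0$ and $\|\xi\|\le0.07$. Thus $[\xi^2]\le0.00245$ and
$\|e^{\pm\xi}-1\|\le0.0726$. Write $[V_1]=K_1v$ and $[V_2]=K_2u$. From Jensen's inequality, (\ref{coef}) and
$e^{\pm\xi}\le1\pm\xi+0.512\xi^2$ we obtain
\begin{equation}\label{K}
\begin{array}{c}
1\le K_1\le1.002+0.024q+0.133q^2,\qquad \int_0^L(K_1-1)\,dy\le0.0314,\\[3pt]
1\le K_2\le1.003+0.052q+0.464q^2\le1.52 .
\end{array}
\end{equation}
We define
\[
P(y)=\int_0^y[V_1],\qquad p(y)=\int_0^y[V_1-V_2],\qquad\varphi^*(y)=-\int_0^yp .
\]
Since $-A\le p\le1.61y$, we have $-2\le\varphi^*\le0.1$. Let $\eta^*$ be the solution on $R$ of
$-\eta^*_{xx}-\eta^*_{yy}=V_1-V_2-[V_1-V_2]$ with Neumann conditions and $[\eta^*]=0$. We call the datum
{\em exact} if $\varphi^*=\varphi$, $\eta^*=\eta$ and $p(L)=\pi/3$. In that case $(V_1,V_2)$ is a solution,
$p$ is the function of section 2, and $A$ is the area of the quadrilateral.

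\begin{proposition}\label{P2}
Consider a datum with $\varphi^*=\varphi$.
\begin{enumerate}
\item If $L=1.26$ then $p(L)>\pi/3$, and if $L=0.95$ then $p(L)<\pi/3$.
\item If $p(L)=\pi/3$, then $p$ is increasing, $v\ge0.518$, $u<0.11$ and $v(L)+u(L)\le0.727$. Moreover
$(v+u)(1+q_0)^{2/3}\le1.32$, and $v+u\le1.253$ for $d\ge0.82$.
\item If $p(L)=\pi/3$, then $\|\eta^*\|\le0.062$ and $\sum_n|(\eta_n^*)'(0)|/(2n\pi)\le0.025$.
\end{enumerate}
\end{proposition}
\begin{proof}
We have $v'=-pv$ and $u'=pu$. As $p\ge-A$, the normalization of $V_2$ gives $u(0)\le0.082$, so
$v(0)\ge1.148$. Also $-v'\le PP'$, whence $v\ge1.148-P^2/2$. Wherever $P\le\pi/3+0.075<1.1222$ it follows
that $v\ge0.518$ and $u=u(0)v(0)/v\le0.2$, so that $p'>0$. If $p(L)\le\pi/3$ this applies to all of $[0,L]$, and
\[
L\le\int_0^{1.1222}\frac{dP}{1.148-P^2/2}<1.257 .
\]

Suppose now that $p$ reaches $\pi/3$, for the first time at $y_1$. On $[0,y_1]$ the function
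$E=v+u+p^2/2$ satisfies $E(0)=H$ and $E'\le pv(K_1-1)$. As long as $E\le1.28$ we have
$pv\le(2E/3)^{3/2}\le0.79$. By (\ref{K}), $E\le1.275$ on $[0,y_1]$, and $E\le1.253$ where $d\ge0.82$. Then
$p'\le K_1(1.275-p^2/2)$ gives
\[
y_1+0.0314\ge\int_0^{\pi/3}\frac{dp}{1.275-p^2/2}>0.983 .
\]
So $y_1>0.95$, and (1) is proved.

Assume $p(L)=\pi/3$ and let $Z=v+u$. Then $Z(L)\le1.275-\pi^2/18<0.727$, and
$-Z'\le pZ\le Z\sqrt{2(1.275-Z)}$. By comparison, for $d\le0.82$,
\[
Z\le\frac{1.275}{\cosh^2(s_0-\lambda_0 d)},\qquad \lambda_0=\sqrt{0.6375},\quad 2\lambda_0\tanh s_0=\pi/3 .
\]
The product of this bound with $(1+q_0)^{2/3}$ has logarithmic derivative
$2\lambda_0\tanh(s_0-\lambda_0 d)-\frac{2\pi}3\,q_0/(1+q_0)$ with respect to $d$. This is concave, zero at
$d=0$ and positive at $d=0.82$. So the product is at most its value at $d=0.82$, which is less than $1.317$.
For $d\ge0.82$ we have $Z(1+q_0)^{2/3}\le1.253\cdot1.051<1.32$.

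Suppose that $u(L)\ge0.11$, so that $v_L:=v(L)\le0.617$. With $P_L=\pi/3+A$ we have
$v\le v_L+(P_L^2-P^2)/2$. Since $uv$ is constant,
\[
\frac{A}{u(L)}\ge\int_0^L\frac{v_L}{v}\,dy\ge\int_0^{P_L}\frac{v_L\,dP}{\left(v_L+(P_L^2-P^2)/2\right)^2}-0.0314 .
\]
The last integral equals $(t^2+t(1-t^2)\,\hbox{artanh}\,t)/P_L$, where $t^2=P_L^2/(2v_L+P_L^2)$. In our range
it decreases with $v_L$ and with $P_L$, and it exceeds $0.72$ for $v_L=0.617$, $P_L=1.1222$. This gives
$A>0.0757$, a contradiction. As $u$ is increasing, (2) follows.

To prove (3) we split
\begin{equation}\label{split}
V_1-V_2=(ve^\omega-ue^{-\omega})+ve^\omega(e^\xi-1)-ue^{-\omega}(e^{-\xi}-1).
\end{equation}
Since $v\le v(L)e^{\pi d/3}$, the $n$-th coefficient of the first term is bounded by
\[
2b_nv(L)e^{-(n-1/3)\pi d}+1.462\,u(L)e^{-n\pi d}.
\]
The second term has norm at most $1.32\cdot1.43\cdot0.0726<0.138$. Each coefficient of the third is at most
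$2\cdot0.11\cdot1.462\cdot0.0726<0.024$.

The coefficient $\eta_n^*$ is obtained by inverting $-\partial_y^2+n^2\pi^2$ on $[0,L]$. The condition at $L$
is Neumann, and at $0$ it is Dirichlet for odd $n$ and Neumann for even $n$. The Green function is bounded by
the Neumann one, which decreases with $n$. For the source $e^{-\lambda d}$, with
$(n-\frac13)\pi\le\lambda\le n\pi$, the Neumann solution increases with $y$. Its maximum is
\[
\int_0^L\frac{\cosh(n\pi y)\,e^{-\lambda d}}{n\pi\sinh n\pi L}\,dy\le\frac{1.04}{n\pi(n\pi+\lambda)} .
\]
As $\sum2b_n/(n(2n-\frac13))\le0.446$, part (2) gives
\[
\|\eta^*\|\le\frac{1.04}{\pi^2}\big(0.446\,v(L)+1.203\,u(L)\big)+\frac{0.138}{\pi^2}+\frac{0.024}{6}
\le0.043+0.014+0.004 .
\]
Finally, $(\eta^*_n)'(0)=0$ for even $n$. For odd $n$ it is the integral of the source against
$\cosh(n\pi d)/\cosh(n\pi L)$, a kernel which decreases with $n$ and is at most
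$e^{-n\pi y}+e^{-n\pi(L+d)}$. So the three terms of (\ref{split}) contribute to the sum in (3) at most
$0.65\cdot0.14/(2\pi)+0.001$, $0.138/(2\pi^2)$ and $0.024/16$. The total is less than $0.025$.
\end{proof}

\subsection{Inequalities on the horizontal segments}
The next result reduces the study of $Q$ to problems in one variable. Let $k_n=(2n-1)\pi/2$.

\begin{proposition}\label{P3}
For an exact datum there is a continuous even function $W(y)$ with
\begin{equation}\label{W}
[V]\le W\le[V]+0.034,\qquad W\le1.27,\qquad\int_0^LW\,dy\le1.21,
\end{equation}
such that the following holds for $|y|<L$ and $f\in H^1(0,1)$.
\begin{enumerate}
\item If $f(0)=0$ and $f=\sum_{n\ge1} f_n\sqrt2\sin k_nx$, then
\[
[f_x^2-Vf^2]\ge(1.02f_1)^2+\sum_{n\ge2}(0.94\,k_nf_n)^2 .
\]
The same is true with the endpoints exchanged. If $f(0)=f(1)=0$, then $[f_x^2-Vf^2]\ge8[f^2]$.
\item Let $e(x)=e^{i(\theta_0+\theta x)}$ with $\theta\in\{0,\pm\pi/4\}$. Let $f$ be complex valued, with
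$f/e$ real at $x=0$ and $x=1$, and put $f_0=\Re[f\bar e]$. Then
\[
[\,|f_x|^2-V|f|^2]\ge(\theta^2-W)f_0^2,
\]
and the inequality is strict unless $f=f_0e$. This applies to any real $f$, with $e=1$ and $f_0=[f]$.
\end{enumerate}
\end{proposition}
\begin{proof}
By symmetry we take $y\ge0$. The function $V=ve^t+ue^{-t}$ is convex in $t=\omega+\xi$, and
$e^t\le e^{0.07}(1+q)^{2/3}$. By Proposition \ref{P2}, $V\le1.42$ wherever $e^{-t}\le10$. The inequality
$e^{-t}>10$ forces $|1-qe^{i\pi x}|<0.0352$, so it only occurs for $d,x<0.0115$. There
$V_1\le0.13$ and $V_2\le0.118\,(3.08x)^{-2/3}$. If $d<0.0115$ then $v+u\le0.74$, and the bound $1.42$
improves to $1.3$. Hence on each segment
\begin{equation}\label{sup}
\hbox{either}\quad V\le1.42\quad\hbox{or}\quad[(V-1.3)_+]\le0.04 .
\end{equation}
Part (1) follows from (\ref{sup}), because $\max f^2\le[f_x^2]$.

Let $\nu_n=[V\cos n\pi x]$, $\nu^2=\sum_{n\ge1}\nu_n^2/n^2$ and $W=[V]+\nu^2/3$. In (2) we expand
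$f=e\sum_{n\in\mathbb Z}f_ne^{in\pi x}$ with real $f_n$, and we put $\tilde f=f-f_0e$. Since
$\sum_{n\ne0}(\theta+n\pi)^{-2}<0.38$, we have $\max|\tilde f|^2\le0.38[|\tilde f_x|^2]$. By (\ref{sup}),
\[
[\,|f_x|^2-V|f|^2]\ge(\theta^2-[V])f_0^2+\sum_{n\ne0}\left(\lambda_nf_n^2-2\nu_{|n|}f_0f_n\right),
\]
with $\lambda_n=0.984(\theta+n\pi)^2-1.42$. The number $n^2(1/\lambda_n+1/\lambda_{-n})$ is largest for
$n=1$, $|\theta|=\pi/4$, and then it is less than $0.321<1/3$. This proves (2).

To estimate $\nu$ we split $V$ as in (\ref{split}). By (\ref{coef}), $ve^\omega$ and $ue^{-\omega}$ contribute
to $\nu_n$ with opposite signs. Together they give at most $vq/3$ for $n=1$ and $vq/8$ for $n\ge2$, hence at
most $0.349\,vq$ in $\nu$. By Parseval's identity $ve^\omega(e^\xi-1)$ contributes at most $0.048$, and
$ue^{-\omega}(e^{-\xi}-1)$ contributes at most $0.01168\,\pi/\sqrt6<0.015$. Therefore
\[
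\nu\le0.063+0.254e^{-2d},\qquad \nu^2/3\le0.034,\qquad\int_0^L\nu^2/3\,dy\le0.0125 .
\]
As $\int_0^L[V]=\pi/3+2A\le1.1972$, it only remains to bound $W$. By (\ref{K}),
\[
W\le(v+u)(1.002+0.024q_0+0.133q_0^2)+0.11\,(0.001+0.028q_0+0.331q_0^2)+\nu^2/3 .
\]
We insert $v+u\le1.253$ for $d\ge0.82$ and $v+u\le1.32(1+q_0)^{-2/3}$ for $d\le0.82$. Both resulting bounds
are largest at $d=0.82$, where they are less than $1.268$.
\end{proof}

\section{A surface of genus three}
We now look for a quadrilateral which fits in the tetrahedron $\mathcal T$.

\begin{proposition}\label{P4}
Consider an exact datum.
\begin{enumerate}
\item If $H=1.23$ then $\alpha<\pi/4$, and if $H=1.25$ then $\alpha>\pi/4$.
\item If $\alpha=\pi/4$ and $\beta\le\pi/2$, then $X_m:=\langle X,n_m\rangle>0$ on $R\setminus S_m$.
\item Let $\alpha=\pi/4$. If $A=0.01$ then $\beta<\pi/2$, and if $A=0.075$ then $\beta>\pi/2$.
\end{enumerate}
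\end{proposition}
\begin{proof}
For (1) we work on $y=0$, where $p=q=0$ and $V=ve^\xi+ue^{-\xi}$. If $H=1.23$, then (\ref{K}) gives
$[V]<1.233<\pi^2/8$, and (\ref{exact}) gives $\alpha<\pi/4$.

Let $H=1.25$ and $\Theta(x)=\int_0^x\sqrt{V/2}$. By Jensen's inequality and (\ref{K}),
$\sqrt{0.625}\le\Theta(1)\le0.792$. By Proposition \ref{P2},(3),
\[
|\gamma|\le0.025+\sum_{n\ \rm odd}\frac1{3n\cosh n\pi L}<0.06 .
\]
From (\ref{gauge}) we get $\langle\hat T,n_2\rangle\ge\cos\Theta$ and $|\langle\hat Y,n_2\rangle|\le0.06\,\Theta$.
Hence $\langle T,n_2\rangle\ge\cos\Theta-0.0036(\frac12+\Theta)$. The unit vector
$B=(\sqrt u\,X+\sqrt v\,N)/\sqrt H$ satisfies $B_x=\Theta'\cos\chi\;T$, where $\chi$ is the angle between
$(a,b)$ and $(\sqrt u,\sqrt v)$. As $u(0)\le0.082$ and $|\xi|\le0.07$, we have $\chi\le0.02$. Since
$B(0)\perp n_2$ and $B(1)\perp n_3$,
\[
\sin\alpha\ge\langle B(1),n_2\rangle\ge\cos(0.02)\,\big(\sin\sqrt{0.625}-0.0026\big)>0.708>\sin\frac\pi4 .
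\]

For (2), we first note that $\int_R(|\nabla f|^2-V_2f^2)>0$ if $f\ne0$ vanishes on one side. For $S_2$ and
$S_3$ this follows from Proposition \ref{P3},(1). For $S_1$ and $S_4$ we have $[f]^2\le2L\int_Rf_y^2$ and
$(f-[f])^2\le[f_x^2]/3$. As $[V_2]\le0.1672$, we get
$\int_RV_2f^2\le8AL\int_Rf_y^2+0.12\int_Rf_x^2$, with $8AL<1$. Now $X_m$ solves
$f_{xx}+f_{yy}+V_2f=0$ and vanishes on $S_m$. On any other side $S_r$ its outer conormal derivative is
$-\langle n_r,n_m\rangle\ge0$. Testing with the negative part of $X_m$ gives $X_m\ge0$. Its even reflection
across the other sides is superharmonic, and so $X_m>0$ outside $S_m$.

For (3) we write $\mathsf a=1-\cos\frac\pi4$ and $\mathsf b=1-\cos\beta$. We have
$\ell_1=\sqrt{u(L)/2}\;[e^{-(\omega+\xi)/2}]$ at $y=L$. The mean is at least $1$. By (\ref{gamma}) with
$s=1/6$ it is at most $1.0628\cdot1.0007+0.2126\cdot0.035<1.071$. Thus
\begin{equation}\label{l1}
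u(L)/2\le\ell_1^2\le0.574\,u(L).
\end{equation}
If $\beta\ge\pi/2$, taking norms in (\ref{exact}) gives
\[
2A^2\ge\mathsf b\ell_1^2+\mathsf a\ell_2^2-\ell_1\ell_2\ge\Big(1-\frac1{4\mathsf a}\Big)\ell_1^2\ge0.073\,u(L).
\]
Since $A\le1.52Lu(L)\le2u(L)$, we get $A>0.018$.

If $\beta\le\pi/2$, then (2) and (\ref{exact}) give
\[
2\int X_1\,dv_g=\mathsf b\ell_1-\ell_2/2>0,\qquad2\int X_2\,dv_g=\mathsf a\ell_2-\ell_1/2>0 .
\]
So $D=\mathsf{ab}-1/4$ lies in $(0,0.0429)$. The Gram matrix of the $n_m$ splits under $\tau$ into the blocks
\[
\begin{pmatrix}\mathsf b&-1/2\\-1/2&\mathsf a\end{pmatrix},\qquad
\begin{pmatrix}2-\mathsf b&-1/2\\-1/2&2-\mathsf a\end{pmatrix}.
\]
Thus the $n_m$ form a basis, and the dual basis satisfies
\[
|n_1^*|^2=|n_4^*|^2\le\frac12\Big(\frac{\mathsf a}D+1.172\Big)\le4\mathsf a^2\,\frac{0.515}D,\qquad
|n_2^*|^2=|n_3^*|^2\le\frac12\Big(\frac1D+0.687\Big)\le\frac{0.515}D .
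\]
Integrating $1=|X|\le\sum X_m|n_m^*|$ we obtain
\[
A\le\sqrt{0.515/D}\,\big(2\mathsf a(\mathsf b\ell_1-\ell_2/2)+\mathsf a\ell_2-\ell_1/2\big)=2\sqrt{0.515D}\;\ell_1 .
\]
By (\ref{l1}), $A^2\le0.0884\cdot0.574\cdot0.11<0.075^2$.
\end{proof}

\begin{theorem}\label{T1}
There is an exact datum with $\alpha=\pi/4$ and $\beta=\pi/2$. Its quadrilateral generates by reflections a
closed embedded minimal surface $\tilde\Sigma\subset\s^3$ of genus $97$, invariant under $G$. The quotient
$\Sigma=\tilde\Sigma/O^*$ is an embedded orientable minimal surface of genus three in $\s^3/O^*$.
\end{theorem}
\begin{proof}
After rescaling $y$ by $L$, the data form a closed bounded convex set $\mathcal K$ in a Banach space with the
uniform norm. The functions $\varphi^*$ and $\eta^*$ depend continuously on the datum. They range in a
relatively compact set, because $V_1-V_2$ is bounded in $L^2$. The exact data form a closed subset, on which
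$\alpha$ and $\beta$ are continuous by elliptic regularity. We extend $\alpha$ and $\beta$ continuously to
$\mathcal K$ by Tietze's theorem. Consider the map
\[
(\varphi,\eta,L,A,H)\longmapsto\big(\varphi^*,\ \eta^*,\ L+\tfrac\pi3-p(L),\ A+\tfrac\pi2-\beta,\
H+\tfrac\pi4-\alpha\big).
\]
We compose its second component with a continuous retraction onto the closed convex set allowed for $\eta$,
and the last three with the nearest point projections onto the intervals (\ref{box}). By Schauder's theorem
the resulting map has a fixed point. There $\varphi^*=\varphi$, and Proposition \ref{P2},(1) forces
$p(L)=\pi/3$. By Proposition \ref{P2},(3) the retraction does not move $\eta^*$, so the datum is exact. Then
Proposition \ref{P4} forces first $\alpha=\pi/4$ and next $\beta=\pi/2$.

Up to an isometry we now have $n_m=e_m$, and the symmetry $\tau$ of $R$ is induced by the rotation $\tau$ of
section 2. By Proposition \ref{P4},(2), $X(R)\subset\mathcal T$, and only $S_m$ is mapped into the face
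$e_m^\perp$.

Let us see that $X$ is injective. Along $S_1$ the vector $T$ describes a curve of length at most
$\sqrt{1.27/2}<0.8$. It starts at an angle $\pi/6$ from $e_2$ and ends at $-e_3$. So
$\langle T,e_2\rangle>0>\langle T,e_3\rangle$ on $S_1$. The function $N_2=\langle N,e_2\rangle$ solves
$f_{xx}+f_{yy}+V_1f=0$ and vanishes on $S_2$. By (\ref{frame}) it is positive on $S_1\setminus\{c\}$, and its
outer derivative is nonnegative on $S_3$ and $S_4$. Arguing as for $X_m$, with Proposition \ref{P3},(1), we
get $N_2>0$ outside $S_2$. By symmetry $N_3=\langle N,e_3\rangle>0$ outside $S_3$.

Consider on $R$ the angles $\vartheta=\arg(z_2+iz_3)\in[0,\pi/4]$ and $\psi=\arg(z_0+iz_1)$ of the point $X$.
If $d\vartheta\wedge d\psi$ vanished somewhere, $N$ would be a combination of their gradients in $\s^3$. By
(\ref{roots}) this would give $N_2N_3<0$ or $N_2=N_3=0$, which is impossible. Moreover $\vartheta$ takes its
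extreme values exactly on $S_2$ and $S_3$. It is strictly monotone on $S_1$, since $X_2$ increases and $X_3$
decreases there, and likewise on $S_4$. Therefore each level set of $\vartheta$ is a single arc, along which
$\psi$ is strictly monotone. So $X$ is injective.

It follows that the $1152$ images of $X(R)$ under $F_4$ form a closed connected embedded minimal surface
$\tilde\Sigma$, and that $G$ preserves it together with its unit normal. Each quadrilateral has total
curvature $-\pi/3$. Hence $\chi(\tilde\Sigma)=-192$ and $\chi(\Sigma)=-4$.
\end{proof}

\section{Second variation of the surface}
We fix the datum of Theorem \ref{T1}. By (\ref{exact}) and (\ref{W}),
\begin{equation}\label{low}
W\ge[V]\ge\frac{\pi^2}8-\frac{p^2}2\ge0.685,\qquad 0.48\,W\le p'\le W .
\end{equation}
For the lower bound on $p'=[V]-2[V_2]$ we have used $[V_2]\le0.1672$.

\begin{proposition}\label{P5}
For $h\in H^1(0,L)$ let
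\[
I_0(h)=\int_0^L(h'^2-Wh^2)\,dy,\qquad I_1(h)=I_0(h)+\frac{\pi^2}{16}\int_0^Lh^2\,dy .
\]
The following quadratic forms are positive definite:
\begin{enumerate}
\item $I_0(h)$, on the functions with $h(0)=0$;
\item $I_0(h)+h(L)^2/0.275$;
\item $I_1(h)+1.19\,h(L)^2+I_1(\hat h)$, on the pairs with $\hat h(0)=(\sqrt2-1)h(0)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) holds because $1.27<(\pi/2L)^2$. For the rest we use that, if $\rho'=W-\theta^2+\rho^2$ on $[0,L]$,
\begin{equation}\label{ric}
\int_0^L\left(h'^2+(\theta^2-W)h^2\right)=\int_0^L(h'+\rho h)^2+\rho(0)h(0)^2-\rho(L)h(L)^2 .
\end{equation}
We take $\mu=\int_0^yW$ as the variable. It ranges over $[0,M]$ with $M\le1.21$, and
$d\rho/d\mu=1+(\rho^2-\theta^2)/W$.

For (2), let $\theta=0$ and $\rho(0)=0$. By (\ref{low}), $p\le\mu$ and $W\ge\pi^2/8-\mu^2/2$. The
corresponding comparison equation has the solution
\[
\frac\pi4\cdot\frac{\tanh s+s/\cosh^2s}{1-s\tanh s},\qquad\mu=\frac\pi2\tanh s,
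\]
which is less than $1.268$ for $\mu\le0.9$. Put $t=M-\mu$ and $\zeta=1/\rho$. Then $\zeta>0.788$ at $t=0.31$,
and $d\zeta/dt=\zeta^2+1/W$. For $0\le t\le0.31$, (\ref{low}) gives $p\le\pi/3-0.48t$. So
$W\ge0.685+0.466t$ and $1/W\le1.46-0.82t$. On this interval $\zeta_0=0.275+1.54t+t^3$ satisfies
\[
\zeta_0'-\zeta_0^2-(1.46-0.82t)\ge0.004-0.027t+0.15t^2>0,
\]
and $\zeta_0(0.31)<0.783$. Hence $\zeta>\zeta_0$ down to $t=0$. Thus $\rho$ exists on $[0,L]$ and
$\rho(L)<1/0.275$, and (\ref{ric}) proves (2).

For (3), let $\theta=\pi/4$. Then $\rho$ is increasing, and
\[
\frac{d\rho}{d\mu}\le\frac{\rho^2+0.06815}{0.685}\quad\hbox{if }|\rho|\ge\frac\pi4,\qquad
\frac{d\rho}{d\mu}\le\frac{\rho^2+0.65315}{1.27}\quad\hbox{if }|\rho|\le\frac\pi4 .
\]
We have
\[
\int_{\pi/4}^{1.19}\frac{0.685\,d\rho}{\rho^2+0.06815}+\int_{0.14}^{\pi/4}\frac{1.27\,d\rho}{\rho^2+0.65315}
>0.275+0.942>M
\]
and
\[
\int_{-\pi/4}^0\frac{1.27\,d\rho}{\rho^2+0.65315}>1.211>M .
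\]
So the solutions with $\rho(L)=1.19$ and with $\rho(L)=0$ exist on $[0,L]$, and they satisfy $\rho(0)>0.14$
and $\rho(0)>-\pi/4$ respectively. Since $(\sqrt2-1)^2\pi/4<0.135$, part (3) follows from (\ref{ric}).
\end{proof}

\begin{theorem}\label{T2}
The embedded orientable minimal surface $\Sigma\subset\s^3/O^*$, of genus three, has index one and nullity
three. Equivalently, the first positive eigenvalue of $(\Sigma,g_\Phi)$ is $1$, and its eigenspace is spanned
by the coordinates of $\bar XN$.
\end{theorem}
\begin{remark}
{\rm It follows that no curvature pinching implies the bound of Schoen's conjecture. The hypothesis on the
fundamental group in Viana's theorem cannot be removed either: necessarily $p_0>48$. We do not know which
other spherical space forms contain such a surface.}
\end{remark}
\begin{proof}
The group $O^*/\{\pm1\}$, which is the symmetric group on four letters, acts on $\Sigma$ by right
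multiplication. Its irreducible representations $\varrho$ are the trivial one, the sign $\hbox{sgn}$, one of
dimension two, the action $\hbox{Ad}$ by conjugation on the imaginary quaternions, and
$\hbox{sgn}\cdot\hbox{Ad}$. The elements $e_1,e_2,l$ are transpositions, while $j,k$ are double
transpositions. The index and the nullity of $\Sigma$ are the sums, with weights $\dim\varrho$, of those of $Q$
on the spaces of smooth vector valued functions on $\tilde\Sigma$ such that
\[
F(azb^{-1})=\varrho(b)F(z),\qquad a,b\in O^* .
\]

The map $z\mapsto\bar z$ belongs to $G$. Put $F'(z)=F(\bar z)$ and $F^\pm=(F\pm F')/2$. Let $Q_+$ and $Q_R$
denote the integral (\ref{Q}) over $R^+$ and over $R$. As $R^+$ is a fundamental domain for $G$, $Q(F)$ is a
positive multiple of
\[
\mathcal Q=Q_+(F^+)+Q_+(F^-).
\]
For $m\le3$ the reflection in $e_m^\perp$ is $z\mapsto e_m\bar ze_m^{-1}$. Therefore
\begin{equation}\label{bc}
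\begin{array}{c}
\varrho(e_m)F^\pm=\pm F^\pm\ \hbox{ on }S_m\quad(m=1,2,3),\\[2pt]
F\circ\tau=\varrho(j)F,\qquad F'\circ\tau=\varrho(l)F' .
\end{array}
\end{equation}

{\em The trivial representation.} Here $F^-$ vanishes on $S_2$ and $S_3$. By Propositions \ref{P3} and
\ref{P5},(1), $\mathcal Q$ is positive definite on the hyperplane $[F^+](0)=0$. It is negative on the
constants. So it has index one and nullity zero.

{\em The sign representation.} Now $F^+$ vanishes on $S_2$ and $F^-$ vanishes on $S_3$. By Proposition
\ref{P3},(1), $\mathcal Q$ is positive definite.

{\em The representation of dimension two.} Here $\varrho(j)=\varrho(k)=\hbox{Id}$, while $\varrho(e_1)$ and
$\varrho(e_2)=\varrho(l)$ are reflections whose axes meet at an angle $\pi/3$. Write $F^+=(f,\phi)$ and
$F^-=(\hat f,\hat\phi)$, with the first components along the axis of $\varrho(e_2)$. Then (\ref{bc}) gives
\[
\begin{array}{c}
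\phi=0\hbox{ on }S_2,\qquad\hat f=0\hbox{ on }S_2\cup S_3,\qquad\hat\phi=\phi\circ\tau,\\[2pt]
\phi=\pm\sqrt3f\ \hbox{ and }\ \hat f=\mp\sqrt3\,\hat\phi\ \hbox{ on }S_1 ,
\end{array}
\]
with a fixed choice of sign. Thus $\mathcal Q=Q_+(f)+Q_R(\phi)+Q_+(\hat f)$. We use the trace inequality
$\int_0^s(h'^2+\kappa^2h^2)\ge\kappa\tanh(\kappa s)\,h(s)^2$. If $\kappa h(0)^2$ is added on the left, the
factor $\tanh(\kappa s)$ can be dropped. By Proposition \ref{P3},(1),
\[
Q_+(\hat f)\ge2[\hat f^2](L)=6[\phi^2](-L).
\]
Expanding $\phi=\sum\phi_n(y)\sqrt2\sin k_nx$, the same proposition gives
\[
Q_R(\phi)+Q_+(\hat f)\ge1.02\,\phi_1(L)^2+\sum_{n\ge2}0.939\,k_n\phi_n(L)^2\ge\frac{[\phi](L)^2}{0.824}.
\]
The last step is the Cauchy-Schwarz inequality, since $[\phi]=\sum\sqrt2\phi_n/k_n$ and
\[
\frac2{1.02\,k_1^2}+\sum_{n\ge2}\frac2{0.939\,k_n^3}<0.795+0.029 .
\]
With $h=[f]$ we conclude that $\mathcal Q\ge I_0(h)+h(L)^2/0.275$. By Proposition \ref{P5},(2) this is
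positive unless $h=0$. If $h=0$, Proposition \ref{P3} gives $\mathcal Q>0$ for $F\ne0$.

{\em The representation ${\rm sgn}\cdot{\rm Ad}$.} Let $\phi$ and $\hat\phi$ be the $i$-components of $F^-$
and $F^+$. Let $f$ and $\hat f$ be their $(j,k)$-components, regarded as complex numbers. Put
$e(x)=e^{i\pi(x-1)/4}$. By (\ref{bc}), $f/e$ and $\hat f/(ie)$ are real on $S_2\cup S_3$, and
\[
\begin{array}{c}
\phi=0\hbox{ on }S_2,\qquad f=-\phi\hbox{ on }S_1,\qquad\phi\circ\tau=-\hat\phi,\\[2pt]
2f\circ\tau=(1-i)\,\overline{f}+(1+i)\,\overline{\hat f}.
\end{array}
\]
Let $h=\Re[f\bar e]$ and $\hat h=\Re[\hat f\,\overline{ie}]$. Since $\overline{e(1-x)}=e^{i\pi/4}e(x)$, the last
relation gives $\sqrt2\,h(0)=h(0)+\hat h(0)$, that is, $\hat h(0)=(\sqrt2-1)h(0)$. On $S_1$ we have
$h(L)^2\le(\frac12+\frac1\pi)[\phi^2](L)$. So Proposition \ref{P3},(1) gives
\[
Q_+(\phi)+Q_+(\hat\phi)=Q_R(\phi)\ge1.02\tanh(2.04L)\,[\phi^2](L)\ge1.19\,h(L)^2 .
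\]
By Proposition \ref{P3},(2), $\mathcal Q\ge I_1(h)+1.19\,h(L)^2+I_1(\hat h)$. Proposition \ref{P5},(3) shows,
as in the previous case, that $\mathcal Q$ is positive definite.

{\em The representation ${\rm Ad}$.} We keep the notation for the components and take
$e(x)=e^{i\pi(1-x)/4}$. Now $f/e$ and $\hat f/(-ie)$ are real on $S_2\cup S_3$, and
\[
\hat\phi=0\hbox{ on }S_2\cup S_3,\qquad\phi\circ\tau=-\phi,\qquad
2f\circ\tau=(1+i)\,\overline{f}+(1-i)\,\overline{\hat f}.
\]
Hence $[\phi](0)=0$. For $h=\Re[f\bar e]$ and $\hat h=\Re[\hat f\,\overline{(-ie)}]$ we get again
$\hat h(0)=(\sqrt2-1)h(0)$. By Propositions \ref{P3} and \ref{P5},(1), $\mathcal Q$ is positive definite on the
hyperplane $h(0)=0$. On the other hand, the component $\bar XN$ of the Gauss map is a nonzero
$\hbox{Ad}$-equivariant Jacobi field, so it lies in the kernel of $\mathcal Q$. Therefore $\mathcal Q\ge0$, and
its kernel is spanned by $\bar XN$.

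Adding the five contributions, $\Sigma$ has index one and nullity three.
\end{proof}

\end{document}
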